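# Hyperuniformity of the spectrum of Schrödinger operators with white noise in dimensions one, two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(\lambda)$ count the eigenvalues of $-\frac12\Delta+V+\xi$ on $\mathbb R^d$, $d\le3$, where $\xi$ is white noise and $V$ grows like $|x|^\kappa$. Djellouli and Gaudreau Lamarre conjectured that $\operatorname{Var}N(\lambda)/\mathbb EN(\lambda)\to0$ at an explicit rate. We prove this for Hölder potentials, find the optimal exponent for smooth potentials, and show that no power rate holds without regularity. The main tool is a weak-disorder Wegner estimate that loses only logarithms of the coupling. It also applies to the Gaussian Anderson model on $\mathbb Z^d$.

## 1. Results

Let $d\in\{1,2,3\}$ and $\kappa>0$. We always assume that $V$ is measurable and
$$c|x|^\kappa-C\le V(x)\le C|x|^\kappa+C.\tag{V}$$
We use two regularity conditions. Both hold for $V=|x|^\kappa$.

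* **(S)** Outside a compact set, $V$ is smooth and $|\partial^\gamma V|\le C_\gamma|x|^{\kappa-|\gamma|}$ for all $\gamma$. If $d=1$, also $xV'(x)\ge c|x|^\kappa$ there.
* **(H)** For some $\alpha\in(0,1]$, $|V(x)-V(x')|\le C(1+|x|)^\kappa|x-x'|^\alpha+C$ whenever $|x-x'|\le1$.

Let $\xi_\varepsilon$ be white noise mollified at scale $\varepsilon$ by an even smooth probability density supported in the unit ball. Put
$$H_\varepsilon=-\tfrac12\Delta+V+\xi_\varepsilon+c_\varepsilon,$$
where $c_\varepsilon$ are the renormalisation constants of (F1) below. Write
$$\beta=\frac d2+\frac d\kappa,\qquad h(\lambda)=\lambda^{d/2-2}+\lambda^{-1/2-1/\kappa},$$
and let $\|\cdot\|_q$ be the $L^q(\mathbb P)$ norm. Throughout, $\lambda$ is large.

**Theorem 1.**

(a) Each ordered eigenvalue of $H_\varepsilon$ converges in probability as $\varepsilon\to0$. The number $N(\lambda)$ of limits in $(-\infty,\lambda]$ satisfies $\mathbb EN(\lambda)\asymp\lambda^\beta$. Set $R(\lambda)=\operatorname{Var}N(\lambda)/\mathbb EN(\lambda)$.

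(b) Under (S), $\|N(\lambda)-\mathbb EN(\lambda)\|_q^2\le C_q(\log\lambda)^{40}h(\lambda)\lambda^\beta$ for every $q<\infty$. In particular,
$$R(\lambda)\le C(\log\lambda)^{40}\big(\lambda^{d/2-2}+\lambda^{-1/2-1/\kappa}\big).$$

(c) The exponent is optimal for every $d$ and $\kappa$. Unless $d=2$ and $\kappa>2$, every $V$ satisfying (S) has $\sup_{\lambda\le\mu\le K\lambda}R(\mu)\ge c\,h(\lambda)$ for some constant $K$. If $d=2$ and $\kappa>2$, some $V$ satisfying (S) has $R(\lambda)\ge c\,h(\lambda)(\log\lambda)^{-4}$ along a sequence $\lambda\to\infty$.

(d) Under (H), $R(\lambda)=O(\lambda^{-\alpha/10})$.

(e) Some $V$ satisfying (V) has $R(\lambda)\ge(\log\lambda)^{-C}$ along a sequence $\lambda\to\infty$.

The first term of $h$ dominates when $(3-d)\kappa\le2$. The optimal exponent then depends only on $d$. In dimension three the optimal power is $\lambda^{-1/2}$ for every $\kappa$.

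**Theorem 2.**

(a) Let $d\in\{2,3\}$ and $(3-d)\kappa\le2$, and assume (S). For every $K$ and all $\lambda^{-K}\le\delta\le\lambda/4$,
$$\mathbb E[N(\lambda+\delta)-N(\lambda)]\le C_K(\log\lambda)^{20}\lambda^{\beta-1}\delta .$$

(b) Let $\mathcal N_g$ be the density of states measure of $-\Delta+gv$ on $\ell^2(\mathbb Z^d)$, for any $d\ge2$, with independent standard Gaussian $v_x$. For $0<g\le\frac12$ and every interval $I$,
$$\mathcal N_g(I)\le C_d\,|I|\log^{9/2}(1/g).$$
Consequently $\sup_{g>0}\mathcal N_g(I)\le C_d|I|\log^{9/2}(1/|I|)$ for $|I|\le\frac12$.

### Previous work and what is new

For $d\le2$, Djellouli and Gaudreau Lamarre [DG], extending [GGL], proved that the variance-to-mean ratio of $\operatorname{Tr}e^{-tH}$ is of order $t^{2-d/2}$. That statistic has infinite moments when $d=3$. In [DG, §1.5.1] they ask for a construction of $N(\lambda)$ and conjecture that $R(\lambda)\to0$ for $d\le3$, at a rate depending on $d$.

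Weyl laws were known on bounded domains and surfaces [MZ, Mo], and eigenvalue asymptotics on an interval [DJY]. We know of no earlier sub-Poisson bound on $\operatorname{Var}N(\lambda)$ for $d\ge2$. The new statements are Theorem 1(b)–(e) and the Wegner estimate behind them. Part (a) is close to known constructions [GL, La, MZ, FMM].

On the lattice, Wegner's bound [We] is $C|I|/g$. Bounds $C|I|^s$ uniform in $g$ were proved for $s<1/2$ by Schenker [Sc] and for $s<2/3$ by Fischer and Hasler [FH1], for more general single-site laws. The conjectured exponent at regular energies is $1$, and Theorem 2(b) reaches it up to a logarithm. A sequel [FH2] concerns Lipschitz equicontinuity. We have not been able to compare its hypotheses with ours and claim no priority over it.

We do not remove the logarithms, prove a lower bound at every $\lambda$, or treat the correlation conjecture of [DG].

### Idea of the proof

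On the scale of one wavelength, the noise has strength $g\asymp\lambda^{d/4-1}$. The variance of $N(\lambda)$ is controlled by a conditional density of states at a single energy. We write that density as a correlation between the noise and a Lipschitz function of the resolvent. The Sudakov–Fernique inequality removes the nonlinearity. What remains is the norm of a Gaussian matrix on a thin energy shell, which is small.

## 2. Tools

Besides textbook Gaussian and elliptic estimates, we use the following results.

**(F1)** [La, MZ]. There are constants $c_\varepsilon$, equal to zero for $d=1$, with the following property. On each box $\Lambda_L=(-L,L)^d$, the Dirichlet operators $-\frac12\Delta+\xi_\varepsilon+c_\varepsilon$ converge in probability in the norm resolvent sense, and so does each ordered eigenvalue. This persists after adding a bounded potential.

**(F2)** [Fu]. If $\mathcal V$ is real and smooth, with $|\partial^\gamma\mathcal V|\le C_\gamma$ for all $|\gamma|\ge2$, then $\|e^{-it(-\Delta+\mathcal V)}\|_{L^1\to L^\infty}\le C|t|^{-d/2}$ for $0<|t|\le c$. The constants depend only on $d$ and $(C_\gamma)$.

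**(F3)** [Tr]. A centred Gaussian $k\times k$ matrix $Y$ with $\|\mathbb EYY^*\|,\|\mathbb EY^*Y\|\le s^2$ satisfies $\mathbb P(\|Y\|\ge t)\le2ke^{-t^2/2s^2}$.

The next lemma expresses the concentration of eigenfunctions near an energy shell, an idea from [SSW]; see also [BDH]. For bounded self-adjoint $T$ and $\Gamma>0$, put
$$S_a=\Gamma^{1/2}(\Gamma+|T-a|)^{-1/2}.$$

**Lemma 1.** If $\|S_aYS_a\|\le\Gamma/4$, $\|\phi\|\le1$ and $\|(T+Y-a)\phi\|\le\Gamma$, then $\phi=S_au$ with $\|u\|\le5$.

*Proof.* Put $u=S_a^{-1}\phi$. Then $\|S_a(T-a-i\Gamma)S_au\|\le\frac\Gamma4\|u\|+2\Gamma$. The left side is at least $\Gamma\|u\|/\sqrt2$. ∎

## 3. An abstract Wegner estimate

On a real separable Hilbert space, let
$$H=A+\sigma\sum_{x\in X}v_xB_x .$$
Here $X$ is finite, the $v_x$ are independent standard Gaussians, and the $B_x\ge0$ are deterministic with $B=\sum B_x\le1$. The self-adjoint operator $A$ is bounded below, has compact resolvent, and is independent of $v$.

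Let $N_H(E)=\operatorname{Tr}1_{(-\infty,E]}(H)$ and define
$$\rho_x(E)=-\sigma^{-1}\mathbb E[v_xN_H(E)]\ge0,\qquad|\rho(E)|^2=\sum_x\rho_x(E)^2.$$
On any energy range where $N_H$ is square integrable,
$$\int_I\rho_x=\mathbb E\operatorname{Tr}B_x1_I(H),\qquad\sigma^2|\rho(E)|^2\le\operatorname{Var}N_H(E).\tag{1}$$
The identity follows by Gaussian integration by parts applied to $\int f(E)N_H(E)\,dE$ for smooth $f\ge0$. The inequality is Bessel's.

**Theorem 3.** Let $n$ exceed an absolute constant, let $r\in[1,n]$ be an integer, and suppose that
$$1/n\le\sigma\le w\le1,\qquad|X|\le n,\qquad\|N_H(2)\|_4\le n.$$
Fix the following deterministic data:

* at most $n$ operators $S_j$ mapping into our space, of rank at most $n$, with $\|S_j\|\le r$ and $\operatorname{Tr}S_j^*B_xS_j\le w^2$ for all $x$;
* a continuous $\vartheta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac52]$;
* bounded self-adjoint operators $D_E$, $E\in(0,2)$.

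Put $f_E(a)=(1-\vartheta(a))/(E-a)$. Let $\Omega$ be an event with $\mathbb P(\Omega^c)\le n^{-40}$ on which the following hold for all $E\in(0,2)$.

* **(A1)** At most $r|X|$ eigenvalues lie in $\{\vartheta\ne0\}$. Each corresponding unit eigenvector satisfies $\|B^{1/2}(\phi-S_ju)\|\le w$ for some $j$ and some $\|u\|\le1$.
* **(A2)** $\|f_E(H)-D_E\|\le w$.
* **(A3)** If $\operatorname{dist}(E,\operatorname{spec}H)\ge n^{-50}$, each $B_x^{1/2}(E-H)^{-1}B_x^{1/2}$ has at most $r$ eigenvalues above $\frac12$.

Assume also:

* **(A4)** $\mathbb E[1_\Omega\operatorname{Tr}1_I(H)]\le\int_I\big(2\sum_x\rho_x+|X|\big)$ for every interval $I\subset(0,2)$.

Then, with an absolute constant $C$,
$$|\rho(E)|\le Cr^4(\log n)^2\,\frac w\sigma\,|X|^{1/2}\qquad\text{for }E\in[\tfrac12,\tfrac32].$$

*Proof.* **Step 1: setup.** By (1), $|\rho|\le n^2$ on $(0,2)$. Put $e(E)=\min(E,2-E)$ and $\mathcal D=\sup_{0<E<2}e(E)|\rho(E)|$. Energies with $e(E)<n^{-2}$ contribute at most $1$, so fix $E$ with $e=e(E)\ge n^{-2}$.

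Let $\Omega_E=\Omega\cap\{\operatorname{dist}(E,\operatorname{spec}H)\ge n^{-50}\}$. By (A4), $\mathbb P(\Omega_E^c)\le2n^{-40}$.

For the eigenpairs $(\mu_k,\phi_k)$ of $H$, put $c_k=\vartheta(\mu_k)/(E-\mu_k)$ and $\mathcal T=\sum|c_k|$. On $\Omega_E$ we have $\mathcal T\le n^{52}$. Using (A4) within distance $e/2$ of $E$, and (A1) elsewhere, gives
$$\mathbb E[1_{\Omega_E}\mathcal T]\le\frac{C\log n}{e}\big(r|X|+|X|^{1/2}\mathcal D\big).\tag{2}$$

**Step 2: integration by parts.** Write $\rho_x=\rho_x(E)$. In Steps 2 and 3 we consider only those $x$ with $\rho_x>4r$. Put $s_x=4r/\rho_x<1$ and
$$\bar N_x=\frac1{s_x}\int_{s_x}^{2s_x}N_{H+sB_x}(E)\,ds.$$
By the Birman–Schwinger principle, on $\Omega_E$ the difference $N_H(E)-N_{H+sB_x}(E)$ counts the eigenvalues of $B_x^{1/2}(E-H)^{-1}B_x^{1/2}$ above $1/s$. By (A3) it is at most $r$ for $s\le2$. Hence
$$-\mathbb E[v_x\bar N_x]=\frac\sigma{s_x}\mathbb E\big[N_{H+s_xB_x}(E)-N_{H+2s_xB_x}(E)\big]\le\frac{2r\sigma}{s_x}=\frac{\sigma\rho_x}2 .$$
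Subtracting this from the definition of $\sigma\rho_x$ yields
$$\frac\sigma2\sum_x\rho_x^2\le-\mathbb E\sum_xv_x\rho_x\big(N_H(E)-\bar N_x\big).\tag{3}$$

Let $\varphi_x(t)=s_x^{-1}|\{s\in[s_x,2s_x]:st>1\}|$. This function is $4s_x$-Lipschitz. For bounded self-adjoint $K$, define
$$\Psi_x(K)=\rho_x\sum_{i\le r}\varphi_x(t_i),$$
where $t_1\ge t_2\ge\cdots$ are the upper min-max values of $B_x^{1/2}KB_x^{1/2}$. On $\Omega_E$,
$$\rho_x(N_H(E)-\bar N_x)=\Psi_x\big((E-H)^{-1}\big).$$
Moreover,
$$|\Psi_x(K)-\Psi_x(K')|\le16r^2\|B_x^{1/2}(K-K')B_x^{1/2}\|.\tag{4}$$

**Step 3: contraction.** This step is a Gaussian form of the vector contraction principle; compare [Ma]. Let $\mathcal K$ be the absolutely convex hull of the operators $S_ju\otimes S_ju$ with $\|u\|\le1$. Set
$$\mathcal M_\tau=\sup_{K\in\tau\mathcal K}\ \sum_x-v_x\big(\Psi_x(D_E+K)-\Psi_x(D_E)\big).$$

Let $\mathbf G_x$ be independent matrices with independent standard Gaussian entries, acting on the finite-dimensional spaces $\sum_j\operatorname{Ran}B_x^{1/2}S_j$. By (4), the $L^2$ increments of the process defining $\mathcal M_\tau$ are dominated by those of
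$$K\mapsto16r^2\sum_x\operatorname{Tr}\mathbf G_xB_x^{1/2}KB_x^{1/2}.$$
The Sudakov–Fernique inequality gives
$$\mathbb E\mathcal M_\tau\le16r^2\tau\,\mathbb E\max_j\|Y_j\|,\qquad Y_j=\sum_xS_j^*B_x^{1/2}\mathbf G_xB_x^{1/2}S_j .$$
Now
$$\mathbb EY_jY_j^*=\mathbb EY_j^*Y_j=\sum_x\operatorname{Tr}(S_j^*B_xS_j)\,S_j^*B_xS_j\le w^2r^2,$$
so (F3) gives $\mathbb E\mathcal M_\tau\le Cr^3w\tau\sqrt{\log n}$.

The process vanishes at $K=0$, so each of its standard deviations is at most $\sqrt{2\pi}\,\mathbb E\mathcal M_\tau$. By Gaussian concentration, there is an event $\Omega'\subset\Omega_E$ with $\mathbb P(\Omega'^c)\le4n^{-40}$ on which
$$\max_x|v_x|\le C\log n,\qquad\mathcal M_\tau\le Cr^3w\tau\log n\quad\text{for all dyadic }\tau\in[1,2n^{52}].$$

On $\Omega'$ write $(E-H)^{-1}=f_E(H)+\sum_kc_k\phi_k\otimes\phi_k$. Replace $f_E(H)$ by $D_E$, and each $\phi_k$ by its approximant from (A1). The result is $D_E+K$ with $K\in\mathcal T\mathcal K$. By (A1), (A2) and Cauchy–Schwarz in $x$,
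$$\sum_x\big\|B_x^{1/2}\big((E-H)^{-1}-D_E-K\big)B_x^{1/2}\big\|\le w|X|+w(1+r)\mathcal T.$$
Thus, on $\Omega'$,
$$-\sum_xv_x\big(\Psi_x((E-H)^{-1})-\Psi_x(D_E)\big)\le Cr^3w\log n\,(|X|+\mathcal T).$$

The sum $\sum v_x\Psi_x(D_E)$ has mean zero, so it may be added inside the expectation in (3). By Hölder's inequality, $\Omega'^c$ then contributes at most $Cn^4n^{-20}\le w$.

**Step 4: conclusion.** Insert these bounds and (2) into (3), and restore the indices with $\rho_x\le4r$. Multiplying by $e^2\le e$ and taking the supremum gives
$$\mathcal D^2\le Cr^4(\log n)^2\frac w\sigma\big(|X|+|X|^{1/2}\mathcal D\big).$$
Since $\mathcal D<\infty$ and $w\ge\sigma$, the theorem follows. ∎

## 4. The lattice: proof of Theorem 2(b)

Take $B_x=\delta_x\otimes\delta_x$ and $\sigma=g$. Varying one $v_x$ changes a counting function by at most one, so $\rho_x\le1/g$. We may therefore assume that $g$ is small. Put $\ell=\log(1/g)$ and $n=g^{-5d}$.

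Tile a large box by cubes of side $\lceil g^{-4}\rceil$. Fix one cube $\Lambda$ and an energy $E_0$. The operator $H_{\rm ext}$ on the rest of the box almost surely does not have the eigenvalue $E_0$. Taking a Schur complement,
$$N_{\rm box}(E_0)=N_{H_{\rm ext}}(E_0)+N_{H_\Lambda-\Sigma}(E_0).$$
Here $\Sigma$ is symmetric and supported on the boundary sites of $\Lambda$. Both $\Sigma$ and $H_{\rm ext}$ are independent of $v|_\Lambda$. For $x\in\Lambda$, we may therefore compute $\rho_x(E_0)$ from $H=H_\Lambda-\Sigma-E_0+1$ at energy $1$.

Let $X$ consist of the sites at distance at least $g^{-2}+2$ from $\mathbb Z^d\setminus\Lambda$. Take $r=5$, $\vartheta\equiv1$ and $D_E=0$. Then (A2) and (A3) are trivial. Condition (A4) follows from $|\Lambda\setminus X|\le Cg^2|\Lambda|$ and $\rho_x\le1/g$.

For (A1), take $T=-\Delta$ on $\mathbb Z^d$, $Y=gv1_\Lambda$ and $\Gamma=C_1g^2\ell^3$. The Bessel function bound $|e^{-itT}(0,0)|\le C(1+|t|)^{-1}$ gives
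$$1_I(T)(0,0)\le C|I|\log(2/|I|)\quad(|I|\le1),\qquad S_a^2(0,0)\le C\Gamma\ell^2.$$
Let $a_j$ be a $\Gamma/2$-net of $[-2,4d+2]$. Since $\mathbb E(S_aYS_a)^2\le g^2S_a^2(0,0)$, (F3) applies. If $C_1$ is large, then with probability at least $1-n^{-40}$ we have $\|Y\|\le1$ and $\|S_{a_j}YS_{a_j}\|\le\Gamma/4$ for all $j$.

Choose a $g^2$-Lipschitz $\chi:\mathbb Z^d\to[0,1]$ that equals $1$ on $X$ and vanishes on the boundary sites and outside $\Lambda$. If $(H_\Lambda-\Sigma)\phi=a\phi$ and $\|\phi\|=1$, then
$$\|(T+Y-a)\chi\phi\|\le2dg^2.$$
If $a\in[-2,4d+2]$, Lemma 1 applies to $\chi\phi$ at the nearest $a_j$. Otherwise $\|\chi\phi\|\le2dg^2$. So (A1) holds with $S_j=5\cdot1_\Lambda S_{a_j}$ and $w=Cg\ell^{5/2}$.

Theorem 3 gives $\sum_{x\in\Lambda}\rho_x(E_0)\le C\ell^{9/2}|\Lambda|$. Sum over cubes, integrate in $E_0$, and let the box grow. This proves the first claim.

The second claim follows from the first, or from $\rho_x\le1/g$, when $g\ge|I|^2$. When $g<|I|^2$, the resolvent identity shows that the mean Green function at height $|I|$ differs from the free one by at most $g|I|^{-2}\le1$. Hence $\mathcal N_g(I)\le C|I|\log(1/|I|)$. ∎

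## 5. Renormalisation and construction

From now on,
$$\ell=\log\lambda,\qquad M=\lambda^{1/2+1/\kappa},\qquad g=(2\lambda)^{d/4}/\lambda .$$
Thus $M^d=\lambda^\beta$ and $h(\lambda)\asymp g^2+1/M$. We say that an event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\lambda^{-K})$ for every $K$, uniformly in small $\varepsilon$. We write such errors as $O(\lambda^{-\infty})$.

Fix $p>0$ and $1\le L\le\lambda^p$; constants may depend on $p$. Let $H_{\varepsilon,L}$ be the Dirichlet restriction of $H_\varepsilon$ to $\Lambda_L$.

In the variable $y=\sqrt{2\lambda}\,x$ we have $\lambda^{-1}\xi_\varepsilon=g\zeta$, where $\zeta=\varrho*\hat\xi$. Here $\hat\xi$ is a standard white noise and $\varrho$ is the rescaled mollifier. Periodising the white noise in $\Lambda_{2L}$ does not change $\zeta$ on $\Lambda_L$, so we may regard $\zeta$ as a stationary field on a torus. Put $Z=(1-\Delta)^{-1}\zeta$.

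**Lemma 2.** There are a deterministic number $c_*$ and a smooth random function $W$ such that
$$\Delta W+|\nabla W|^2-W=g\zeta+c_*,$$
and w.o.p. $\|Z\|_\infty\le C\ell$ and $\|W+gZ\|_\infty\le Cg^2\ell^2$.

We will use $W$ for an exponential transform, as in [HL, MZ]. The proof uses the Maurey–Pisier rotation [Pi]. Using concentration in place of diagrams is in the spirit of [LOTT].

*Proof.* First solve the equation with $c_*=0$. Constant sub- and supersolutions give a smooth solution. By the maximum principle it is unique and is a $1$-Lipschitz function of $g\zeta$ in the sup norm. The implicit function theorem gives its derivative with respect to $\zeta$ as $-gP_W$, where
$$P_W=(1-\Delta-2\nabla W\cdot\nabla)^{-1}=(a-\nabla\cdot a\nabla)^{-1}a,\qquad a=e^{2(W-W(0))}.$$

The map $1-\Delta:W^{1,4}\to W^{-1,4}$ is an isomorphism, and $L^2\subset W^{-1,4}$ and $W^{1,4}\subset C^{1/4}$. All bounds are uniform over tori of side at least $1$. A Neumann series therefore gives a constant $\delta\in(0,1)$ such that
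$$\|P_W-P_0\|_{L^2\to C^{1/4}}\le C\operatorname{osc}W\qquad\text{if }\operatorname{osc}W\le\delta.$$
Also, for deterministic $P:L^2\to C^{1/4}$, Dudley's bound and Gaussian concentration show that $\|P\zeta\|_\infty$ has $L^{\ell^2}(\mathbb P)$ norm at most $C\ell\|P\|$.

Let $\zeta'$ be an independent copy of $\zeta$. Put $\zeta_\theta=\zeta\cos\theta+\zeta'\sin\theta$, with associated fields $W_\theta,Z_\theta$, and let $o_\theta=\operatorname{osc}W_\theta$. Define
$$J_\theta=\|P_0\dot\zeta_\theta\|_\infty+1_{\{0<o_\theta\le\delta\}}\,o_\theta^{-1}\|(P_{W_\theta}-P_0)\dot\zeta_\theta\|_\infty .$$
Since $\dot\zeta_\theta$ is independent of $\zeta_\theta$, Minkowski's and Markov's inequalities give
$$g\int_0^{\pi/2}J_\theta\,d\theta\le\nu:=Cg\ell$$
outside an event of probability $e^{-\ell^2}$. While $o_\theta\le\delta$, we have
$$\|\dot W_\theta\|_\infty\le gJ_\theta,\qquad\|\dot W_\theta+g\dot Z_\theta\|_\infty\le go_\theta J_\theta.$$
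For large $\lambda$, $16\nu\le\delta$. Outside the exceptional event, $o_0\le\delta/2$ therefore implies $o_\theta\le o_0+2\nu<\delta$ for all $\theta$, and
$$\|W-W'\|_\infty\le\nu,\qquad\|(W+gZ)-(W'+gZ')\|_\infty\le\nu(o_0+2\nu).\tag{5}$$

We next make an observation. Let $F'$ be an independent copy of a stationary field $F$, and let $\mathcal G$ be an event, determined by the noise of $F$, of probability at least $\frac12$. Suppose $\mathbb P(\mathcal G,\|F-F'\|_\infty>s)\le\pi_0<\frac14$. Fubini gives a deterministic $f$ with $\mathbb P(\|F-f\|_\infty>s)\le2\pi_0$. By stationarity, $f$ is everywhere within $s$ of a fixed median $m$ of $F(0)$. Hence $\mathbb P(\|F-m\|_\infty>2s)\le2\pi_0$.

Applied to the first bound in (5), this shows
$$\mathbb P(\operatorname{osc}W\le\delta/2)\ge\tfrac12\ \Longrightarrow\ \mathbb P(\operatorname{osc}W\le4\nu)\ge1-2e^{-\ell^2}.$$
The same implication, with the same $\nu$, holds for every coupling in $[0,g]$. Its premise holds at coupling $0$. Since $4\nu\le\delta/4$ and $W$ is $\|\zeta\|_\infty$-Lipschitz in the coupling, the premise propagates to $g$ in small steps.

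Finally apply the observation to $F=W+gZ$, with $\mathcal G=\{o_0\le4\nu\}$ and $s=6\nu^2$. Let $c_*$ be the resulting median, and replace $W$ by $W-c_*$. ∎

For $u=e^W\psi$ in $H^1_0$ of the rescaled box, integration by parts gives
$$\langle u,(-\Delta+g\zeta+c_*)u\rangle=\int e^{2W}\big(|\nabla\psi|^2-W\psi^2\big).\tag{6}$$
On the rescaled $\Lambda_1$, the lowest eigenvalue of this form is $O(g\ell+1/\lambda)$ w.o.p. Comparing with the tightness in (F1), the deterministic number $b=c_\varepsilon/\lambda-c_*$ satisfies $|b|\le Cg\ell$.

Put $U(y)=\lambda^{-1}V(x)+b$. On the rescaled box, with Dirichlet conditions, define
$$\mathsf H_0=-\Delta+U,\qquad\mathsf H=\mathsf H_0+g\zeta+c_*\cong\lambda^{-1}H_{\varepsilon,L}.$$
Fix $C_0$ such that $U\ge20$ for $|y|\ge C_0M$. The following four properties hold w.o.p.

**(P1)** $-\frac12\Delta+\xi_\varepsilon+c_\varepsilon\ge-\lambda$ on $\Lambda_L$, and $\mathsf H,\mathsf H_0\ge-\frac12$. This is immediate from (6).

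**(P2)** If $L=\lambda^p$ with $p>1/\kappa$, then $cM^d\le N_{\mathsf H}(1)\le N_{\mathsf H}(7)\le CM^d$, and likewise for $\mathsf H_0$. This follows from (6), (V) and Dirichlet–Neumann bracketing.

**(P3)** Every unit eigenfunction of $\mathsf H$ with eigenvalue $E\le3$ satisfies
$$\phi(y)^2\le C\int_{|y'-y|\le1}\phi^2,\qquad\int_{|y|\ge2C_0M}\phi^2\le CM^{-2}.$$
The first bound is Moser's local estimate for the subsolution $e^{-W}|\phi|$, extended by zero. The second follows from $\langle\chi\phi,(\mathsf H-E)\chi\phi\rangle=\|\phi\nabla\chi\|^2$, with a cutoff $\chi$ supported in $|y|\ge C_0M$.

**(P4)** With $G=(\mathsf H+1)^{-1}$, $G_0=(\mathsf H_0+1)^{-1}$ and $Y=-gG_0\zeta G_0$,
$$\|Y\|\le Cg\ell,\qquad\|G-G_0-Y\|\le Cg^2\ell^2.$$
To see this, note that by (6), $G=\mathcal R(W)$, where
$$\mathcal R(W)=e^W\big(-\nabla\cdot e^{2W}\nabla+e^{2W}(U+1-W)\big)^{-1}e^W.$$
Since $U+1\ge\frac12$, a Neumann series of forms shows that $\mathcal R$ is analytic near $0\in L^\infty$, with universal bounds. For smooth $f$,
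$$\mathcal R(f)=(\mathsf H_0+1+\Delta f+|\nabla f|^2-f)^{-1},$$
so $\mathcal R'(0)f=G_0((1-\Delta)f)G_0$. Thus $Y=\mathcal R'(0)(-gZ)$, and Lemma 2 gives (P4).

### Proof of Theorem 1(a)

Take a partition $\sum_{j\ge0}\chi_j^2=1$ with $\sum|\nabla\chi_j|^2\le CL^{-2}$. Here $\chi_0$ is supported in $\Lambda_L$, and for $j\ge1$, $\chi_j$ is supported in $\Lambda_{2^jL}\setminus\Lambda_{2^{j-2}L}$.

Apply (P1) on $\Lambda_{2^jL}$ with $(2^jL)^{\kappa/2}$ in place of $\lambda$. With probability $1-O(L^{-\infty})$, we get $H_\varepsilon\ge cL^\kappa$ on the support of every $\chi_j$, $j\ge1$. The IMS localisation formula then gives, for all ordered eigenvalues,
$$\min\{\lambda_k(H_{\varepsilon,L}),cL^\kappa\}-CL^{-2}\le\lambda_k(H_\varepsilon)\le\lambda_k(H_{\varepsilon,L}).\tag{7}$$
Together with (F1), this proves convergence in probability.

Let $N_\varepsilon$ be the counting function of $H_\varepsilon$. By (7) and (P2), $N_\varepsilon(\lambda)\asymp\lambda^\beta$ w.o.p. Applying this at every $\mu\ge\lambda$ gives
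$$\|N_\varepsilon(\lambda)\|_q\le C_q\lambda^\beta.\tag{8}$$
Hence $N_\varepsilon(\lambda)\to N(\lambda)$ in every $L^q$, for all but countably many $\lambda$. Bounds extend to the remaining $\lambda$ by right continuity. ∎

## 6. Upper bounds

In this section we assume either (S) with $d\ge2$, or (H). Take $L=\lambda^p$ with $p>1/\kappa$, and $\varepsilon\sqrt{2\lambda}\le1$. Set
$$\delta_0=\max(1/\lambda,1/M)\ \text{ under (S)},\qquad\delta_0=\lambda^{-\alpha/(2+2\alpha)}\ \text{ under (H)}.$$
For $\Gamma\in[\delta_0,1]$, put $\Theta=\Gamma\ell$ if $d\ge2$, and $\Theta=\Gamma^{1/2}$ if $d=1$.

### 6.1 The operator without noise

**Lemma 3.** If $I\subset[-1,8]$ is an interval of length $\Gamma$, then $1_I(\mathsf H_0)(y,y)\le C\Theta$.

*Proof.* Let $\chi$ be a smooth cutoff on scale $M$, equal to $1$ for $|y|\le C_0M$ and to $0$ for $|y|\ge2C_0M$. There is a uniformly bounded $\tilde U$ on $\mathbb R^d$ with
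$$|U-\tilde U|\le C\delta_0\ \text{ on }\operatorname{supp}\chi,\qquad|\partial^\gamma\tilde U|\le C_\gamma\delta_0^{1+|\gamma|/2}\quad(|\gamma|\ge2).$$
Under (S), smooth $V$ on a compact set and multiply $U-b$ by $\chi(y/2)$. The derivatives are then $O(\lambda^{-1-|\gamma|/2}(\lambda\delta_0)^2)$, which suffices because $\lambda\delta_0\ge1$. Under (H), mollify $\chi(y/2)U$ at scale $1/\delta_0$.

Let $\tilde H=-\Delta+\tilde U$. By (F2) in the variable $\sqrt{\delta_0}\,y$, and by heat kernel bounds,
$$\|e^{-\tilde H}e^{-it\tilde H}e^{-\tilde H}\|_{L^1\to L^\infty}\le C\min(1,|t|^{-d/2}),\qquad|t|\le c/\delta_0 .$$
Majorise the indicator of an interval $I'\subset(-\infty,10]$ of length $\Gamma$ by a nonnegative function with Fourier transform $O(\Gamma)$ supported in $|t|\le c/\Gamma$. This gives $\|1_{I'}(\tilde H)\|^2_{L^2\to L^\infty}\le C\Theta$.

Sum over such intervals, and use $H^2\subset L^\infty$ for the higher spectrum. For $E\in I$ we obtain
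$$\|(\tilde H-E-i\Gamma)^{-1}\|^2_{L^2\to L^\infty}\le C\Theta/\Gamma^2.$$

Let $u$ be a unit vector in $\operatorname{Ran}1_I(\mathsf H_0)$. Since $\|[\Delta,\chi]u\|\le C/M\le C\Gamma$, we have $\|(\tilde H-E-i\Gamma)\chi u\|\le C\Gamma$. So $\|\chi u\|_\infty^2\le C\Theta$.

Similarly, $\|(-\Delta+\max(U,20)-E)(1-\chi)u\|\le C\Gamma$. The Dirichlet inverse of this operator is dominated pointwise by $(1-\Delta)^{-1}$. So $\|(1-\chi)u\|_\infty\le C\Gamma$. ∎

Define $S_a$ using $T=G_0$, for $a\in[\frac14,2]$, and let $P=1_{(-\infty,7]}(\mathsf H_0)$. Summing Lemma 3 over intervals gives the first of the bounds
$$(PS_a^2)(y,y)\le C\Theta\ell,\qquad\|(1-P)S_a\|\le\sqrt{8\Gamma}.\tag{9}$$
The second holds because $G_0\le\frac18$ on the range of $1-P$.

For $K=PS_aG_0$ we have $\mathbb E(K\zeta K)^2\le\sup_yK^2(y,y)\,K^2$, because the covariance of $\zeta$ is dominated by that of white noise. Apply (F3) to $PS_aYS_aP=-gK\zeta K$. Bound the other blocks by (9) and (P4). For each $a$, w.o.p.,
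$$\|S_aYS_a\|\le Cg\ell\sqrt{\Theta\ell}.\tag{10}$$

### 6.2 The hypotheses of Theorem 3

Choose $\Gamma=h(\lambda)\ell^5$ under (S), and $\Gamma=\delta_0$ under (H). The right side of (10) is then $o(\Gamma)$.

Let $n$ be a fixed large power of $\lambda$, and set
$$X=\{x\in\mathbb Z^d:|x|\le4C_0M\},\quad B_x=\varrho*1_{x+[0,1)^d},\quad r=\lceil C\ell^d\rceil,\quad w=C\sqrt{\Theta\ell}.$$
Take $S_j=5PS_{a_j}$ for a $\Gamma/2$-net $(a_j)$ of $[\frac14,2]$. Take $\vartheta$ smooth and zero on $[3,\infty)$, and $D_E=f_E(\mathsf H_0)$. Let $\Omega$ be the event on which the bounds of Lemma 2 hold and (10) holds at every $a_j$. It holds w.o.p.

The bound $\operatorname{Tr}S_j^*B_xS_j\le w^2$ follows from (9).

**(A1).** An eigenfunction with eigenvalue at most $3$ satisfies $\|(G_0+Y-a_j)\phi\|\le\Gamma$ for some $j$, by (P4). Apply Lemma 1, (9) and (P2).

**(A2).** The function $s\mapsto f_E(1/s-1)$ is smooth on $[0,2]$, uniformly in $E\in(0,2)$. It is therefore operator Lipschitz. Apply (P4).

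**(A3).** We use a Caccioppoli iteration, as in [BH]. Let $Q_0\supset\operatorname{supp}B_x$ be a cube of side $4$. Let $m=\lceil100\log n\rceil$, and let $Q_i$ be the concentric cube of side $4+2i/m$.

For $f$ supported in $Q_0$, write $(E-\mathsf H)^{-1}f=e^W\psi$. Require $\psi$ to have mean zero on each cell of the grid of mesh $1/(km)$ in $Q_m$, where $k$ is a large fixed integer. This imposes $Cm^d\le r$ linear conditions on $f$.

By (6), Caccioppoli's inequality gives $\|\nabla\psi\|_{L^2(Q_i)}\le C(m\|\psi\|_{L^2(Q_{i+1})}+\|f\|)$. Poincaré's inequality on the cells then gives
$$\|\psi\|_{L^2(Q_i)}\le\tfrac12\|\psi\|_{L^2(Q_{i+1})}+\|f\|/m.$$
Hence $\|\psi\|_{L^2(Q_0)}\le(2^{1-m}n^{50}+2/m)\|f\|$. So $\langle f,(E-\mathsf H)^{-1}f\rangle\le\frac12\|f\|^2$ on a subspace of codimension at most $r$, which proves (A3).

**(A4).** On $\Omega$, (P3) gives $\langle\phi,B\phi\rangle\ge\frac12$ for eigenvalues at most $3$. Now use (1).

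With $v_x=\hat\xi(x+[0,1)^d)$, we can write $\mathsf H=A+g\sum v_xB_x$ with $A$ independent of $v$. Theorem 3 and (8) give, for $I\subset[\frac12,\frac32]$,
$$\mathbb E\operatorname{Tr}1_I(\mathsf H)\le C\ell^{4d+2}\frac wg\,M^d|I|+O(\lambda^{-\infty}).\tag{11}$$
In the setting of Theorem 2(a), $w/g\le C\ell^{7/2}$. That theorem follows from (11) and (7) with $p$ large, on letting $\varepsilon\to0$.

### 6.3 Proof of Theorem 1(b) for $d\ge2$, and of Theorem 1(d)

Fix $q\ge2$. Put
$$\eta=\lambda^{-(2q+1)\beta-1},\qquad L=1/\eta,\qquad t_0=\eta^2\lambda^{-2\beta},\qquad n=\eta^{-3}.$$
Let $f$ decrease smoothly from $1$ to $0$ on $I=[1,1+\eta]$, with $|f'|\le2/\eta$. Set $F=\operatorname{Tr}f(\mathsf H)$.

By (7) and (11), $\mathbb P(F\ne N_\varepsilon(\lambda))\le C\lambda^{\beta+1}\eta$. By (8) and Hölder's inequality,
$$\|F-N_\varepsilon(\lambda)\|_q\le C_q .$$

The Malliavin derivative of $F$ with respect to $\hat\xi$ is $DF=g\,\varrho*\sum_kf'(\mu_k)\phi_k^2$. Applying (P3) with every $\mu\ge\lambda$ in place of $\lambda$ shows that $\max_{\mu_k\le2}\|\phi_k\|_\infty$ has bounded moments of all orders. So the spatial $L^2$ norm $\|DF\|$ is $O(\lambda^\beta/\eta)$ in every $L^{q'}(\mathbb P)$.

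Realise $\hat\xi$ as the value at time $1$ of a cylindrical Brownian motion. Let $\mathbb E_t$ denote conditional expectation given its path up to time $1-t$. The Clark–Ocone formula and the Burkholder–Davis–Gundy inequality give
$$\|F-\mathbb EF\|_q^2\le C_q\int_0^1\big\|\,\|\mathbb E_tDF\|\,\big\|_q^2\,dt.\tag{12}$$
The range $t\le t_0$ contributes $O(1)$.

Let $t\ge t_0$. The unrevealed noise is $\sqrt t$ times a white noise. Conditionally, $\mathsf H$ therefore has the form required in Theorem 3, with $\sigma=g\sqrt t\ge1/n$. By Markov's inequality and (8), w.o.p.
$$\mathbb E_t1_{\Omega^c}\le n^{-40},\qquad\mathbb E_tN_{\mathsf H}(2)^4\le n^4.$$
The verification in §6.2 was pointwise on $\Omega$, so Theorem 3 applies conditionally. The numbers $m_x=\mathbb E_t\operatorname{Tr}B_x1_I(\mathsf H)$ thus satisfy
$$\Big(\sum_xm_x^2\Big)^{1/2}\le C\eta\,\ell^{4d+2}\frac w{g\sqrt t}M^{d/2}.$$

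On $\Omega$, (P3) gives, for each eigenfunction with eigenvalue in $I$,
$$\phi(y)^2\le C\sum_{x\in X,\ |x-y|\le C}\langle\phi,B_x\phi\rangle+e_\phi(y),\qquad\|e_\phi\|\le CM^{-2}\langle\phi,B\phi\rangle .$$
Here $e_\phi$ is the restriction of $\phi^2$ to $|y|\ge3C_0M$. Since $M^{-2}|X|^{1/2}\le C$, we obtain
$$\|\mathbb E_t[1_\Omega DF]\|\le\frac{Cg}\eta\Big(\sum_xm_x^2\Big)^{1/2}\le C\ell^{4d+2}wM^{d/2}t^{-1/2}.$$
All exceptional events contribute $O(\lambda^{-\infty})$ to (12). Therefore, uniformly in small $\varepsilon$,
$$\|N_\varepsilon(\lambda)-\mathbb EN_\varepsilon(\lambda)\|_q^2\le C_q\ell^{8d+5}w^2M^d .$$
Under (S), $w^2=Ch(\lambda)\ell^7$. Under (H), $w^2\le C\ell^2\lambda^{-\alpha/8}$. Let $\varepsilon\to0$. ∎

## 7. Proof of Theorem 1(b) for $d=1$

Here $\xi=\mathsf B'$ for a Brownian motion $\mathsf B$. By (7), $N$ counts the eigenvalues of the usual operator defined by its quadratic form [GL].

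Let $V_0$ be smooth and equal to $V$ outside a compact set. Let $x_-<x_+$ solve $V=\lambda+\ell^2$, and put $k=(2\max(\lambda-V_0,\ell^2))^{1/2}$. On $[x_-,x_+]$ define the measure
$$\mathfrak m(dx)=\Big(\frac{|2(\lambda-V)-k^2|}{k}+\frac{|k'|}{k}+\frac1{k^2}\Big)dx .$$
Where $V\ge\lambda/2$, (S) gives $|V'|\asymp\lambda^{1-1/\kappa}$. Changing variables to $V$ there shows that the total mass is at most $C(1+\lambda^{1/\kappa-1})\ell^3$. Divide $[x_-,x_+]$ into at most that many intervals $J$, each of mass at most $1$.

Let $N_J$ be the Dirichlet counting function on $J$ at energy $\lambda$. The Prüfer angle, defined by $\tan\theta=ku/u'$, solves
$$d\theta=\Big(k+\frac{2(\lambda-V)-k^2}k\sin^2\theta+\frac{k'}{2k}\sin2\theta+O(k^{-2})\Big)dx-\frac2k\sin^2\theta\,d\mathsf B,$$
where the $O(k^{-2})$ term is the Itô correction. Sturm's oscillation theorem gives $\|N_J-\pi^{-1}\int_Jk\|_q\le C_q$.

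Now consider the two outer half-lines. On each unit interval $Q$, integration by parts gives
$$\Big|\int_Qu^2\,d\mathsf B\Big|\le\tfrac14\int_Q|u'|^2+C\big(1+(\operatorname{osc}_Q\mathsf B)^2\big)\int_Qu^2.$$
On these half-lines, $V-\lambda\ge\ell^2$ and $V$ grows polynomially. So $N_J=0$ there w.o.p. Since $N_J\le N(\lambda)$, (8) gives $\|N_J\|_q\le C_q$.

Imposing Dirichlet conditions at two points lowers $N(\lambda)$ by $0$, $1$ or $2$. Resampling the noise in any one piece $J$ therefore changes $N(\lambda)$ by at most $2+|N_J-N_J'|$, which is bounded in $L^q$. Burkholder's inequality gives
$$\|N(\lambda)-\mathbb EN(\lambda)\|_q^2\le C_q(1+\lambda^{1/\kappa-1})\ell^3=C_q\ell^3h(\lambda)\lambda^\beta.\qquad∎$$

## 8. Lower bounds: proof of Theorem 1(c) and (e)

Take $L=\lambda^p$ with $p$ large, and $X,B_x,v_x$ as in §6.2. Suppose that w.o.p. $\mathsf H$ has at least $m\ge1$ eigenvalues in a deterministic interval $I\subset(0,2)$, along a sequence $\varepsilon\to0$.

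By (P3), $\int_I\sum_x\rho_x\ge m/3$. By (1) and Cauchy–Schwarz, $\int_I(\operatorname{Var}N_{\mathsf H}(E))^{1/2}dE\ge cgmM^{-d/2}$. By (7) and (8), removing the box changes this integral by $O(\lambda^\beta/L)$. Letting $\varepsilon\to0$ gives
$$\sup_{E\in I}\operatorname{Var}N(\lambda E)\ge c\,\frac{g^2m^2}{|I|^2M^d}.\tag{13}$$
This uses only (V).

**The case $(3-d)\kappa\le2$.** Take $I=(1/K,1]$ with $K$ large. Since $N_\varepsilon(\mu)\asymp\mu^\beta$ w.o.p., we may take $m=cM^d$. Then (13) gives $\sup_{\lambda/K\le\mu\le\lambda}R(\mu)\ge cg^2\asymp h(\lambda)$.

**The case $d=1$, $\kappa>1$.** Each eigenvalue is strictly increasing along a strictly positive Cameron–Martin direction, so its law has no atoms. Thus $\mathbb EN$ is continuous, and it takes a half-integer value in $[\lambda,K\lambda]$. At that point $\operatorname{Var}N\ge\frac14$. Since $h(\lambda)\lambda^\beta\asymp1$, the claim follows.

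**The case $d=2$, $\kappa>2$.** Start from $|x|^\kappa$ and take a rapidly increasing sequence of $\lambda$. For each such $\lambda$, choose $y_0$ with $|y_0|=4M$. Modify $V$ smoothly inside $|y-y_0|\le2M$ so that
$$V/\lambda=\tfrac12+|y-y_0|^2/M^2\qquad\text{for }|y-y_0|\le M.$$
This preserves (V) and (S).

The harmonic oscillator level nearest $1$ has multiplicity $m\asymp M$, and its eigenfunctions are exponentially small for $|y-y_0|\ge0.9M$. So $G_0$ has at least $m$ eigenvalues within $O(\lambda^{-\infty})$ of some $a=\frac12+o(1)$.

Apply (10) with $\Gamma=1/M$. It gives, w.o.p.,
$$\pm Y\le\theta(\Gamma+|G_0-a|),\qquad\theta=Cg\ell^2M^{1/2}=o(1).$$
By min-max and (P4), $\mathsf H$ has at least $m$ eigenvalues in a deterministic interval of length $Cg\ell^2M^{-1/2}$. Passing to a sequence of $\varepsilon$ along which $b$ converges, we may take this interval independent of $\varepsilon$. Now (13) gives a variance of at least $cM\ell^{-4}$, hence a ratio of at least $c\,h(\lambda)\ell^{-4}$. This completes (c).

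**Part (e).** Again start from $|x|^\kappa$ and take a rapidly increasing sequence of $\lambda$. On the shell $M\le|y|\le2M$, set $V/\lambda=2$, except on balls of radius $r_0$ spaced $\ell^2$ apart, where we set $V/\lambda=\frac12$. Choose $r_0$ so that a single such well has ground state energy $1$. Condition (V) holds.

The truncated ground states are $m\asymp M^d\ell^{-2d}$ disjointly supported approximate eigenfunctions, with error $O(\lambda^{-\infty})$. By (P4) and $|b|\le Cg\ell$, w.o.p. $\mathsf H$ has at least $m$ eigenvalues within $Cg\ell$ of $1$. Then (13) gives $R\ge c\ell^{-4d-2}$ at some energy comparable to $\lambda$. ∎

## References

* [BDH] A. Black, R. Drogin, F. Hernández, *Self-consistent equations and quantum diffusion for the Anderson model*, arXiv:2506.06468.
* [BH] M. Bebendorf, W. Hackbusch, *Existence of $\mathcal H$-matrix approximants to the inverse FE-matrix of elliptic operators with $L^\infty$-coefficients*, Numer. Math. 95 (2003).
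* [DG] Y. Djellouli, P. Y. Gaudreau Lamarre, *Optimal covariance estimates for Schrödinger semigroups with white noise in $d=1,2$*, arXiv:2607.17393.
* [DJY] Y. Dong, W. Jian, X. Yuan, *High-energy asymptotics for finite-interval Schrödinger operators with Gaussian white-noise potential*, arXiv:2606.22426.
* [FH1] J. Fischer, D. Hasler, *On Hölder equicontinuity of the integrated density of states for random Schrödinger operators on $\mathbb Z^d$*, arXiv:2611.25077.
* [FH2] J. Fischer, D. Hasler, *On Lipschitz equicontinuity of random Schrödinger operators on lattices*, arXiv:2611.32521.
* [FMM] L. Ferdinand, S. Mackowiak, A. Minguella, *Stochastic PDE construction of some non-local or non-translation-invariant Anderson operators in the full subcritical regime*, arXiv:2610.05391.
* [Fu] D. Fujiwara, *Remarks on convergence of the Feynman path integrals*, Duke Math. J. 47 (1980).
* [GGL] P. Y. Gaudreau Lamarre, P. Ghosal, Y. Liao, *Spectral rigidity of random Schrödinger operators via Feynman–Kac formulas*, arXiv:1908.08422.
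* [GL] P. Y. Gaudreau Lamarre, *Semigroups for one-dimensional Schrödinger operators with multiplicative Gaussian noise*, arXiv:1902.05047.
* [HL] M. Hairer, C. Labbé, *A simple construction of the continuum parabolic Anderson model on $\mathbb R^2$*, Electron. Commun. Probab. 20 (2015).
* [La] C. Labbé, *The continuous Anderson Hamiltonian in $d\le3$*, arXiv:1809.03718.
* [LOTT] P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis, *A diagram-free approach to the stochastic estimates in regularity structures*, Invent. Math. 237 (2024).
* [Ma] A. Maurer, *A vector-contraction inequality for Rademacher complexities*, Algorithmic Learning Theory (2016).
* [Mo] A. Mouzard, *Weyl law for the Anderson Hamiltonian on a two-dimensional manifold*, arXiv:2009.03549.
* [MZ] T. Matsuda, W. van Zuijlen, *Anderson Hamiltonians with singular potentials*, arXiv:2211.01199.
* [Pi] G. Pisier, *Probabilistic methods in the geometry of Banach spaces*, Lecture Notes in Math. 1206 (1986).
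* [Sc] J. Schenker, *Hölder equicontinuity of the integrated density of states at weak disorder*, Lett. Math. Phys. 70 (2004).
* [SSW] W. Schlag, C. Shubin, T. Wolff, *Frequency concentration and localization lengths for the Anderson model at small disorders*, J. Anal. Math. 88 (2002).
* [Tr] J. Tropp, *User-friendly tail bounds for sums of random matrices*, Found. Comput. Math. 12 (2012).
* [We] F. Wegner, *Bounds on the density of states in disordered systems*, Z. Phys. B 44 (1981).
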